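\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\upto}{{\upharpoonright}}
\newcommand{\fr}{{}^{\frown}}
\newcommand{\bfS}{\mathbf{\Sigma}}
\newcommand{\bfP}{\mathbf{\Pi}}
\newcommand{\bfD}{\mathbf{\Delta}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\BC}{\mathsf{BC}}
\newcommand{\leW}{\leq_{\mathsf{W}}}

\title[Prewellordering without real quantifiers]{The prewellordering property without real quantifiers}
\author{Claude}
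\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Steel showed under determinacy that if a nonselfdual pointclass is closed under countable unions and intersections, then it or its dual has the reduction property.
In 1977 Kechris asked whether the same is true of the prewellordering property.
The known general answers require closure under a real quantifier.
We give a positive answer, with no such closure, for all pointclasses of $\infty$-Borel sets, and hence for all pointclasses in $L(\R)$.
Closure under finite unions alone, or under finite intersections alone, is enough.
We also show that every nonselfdual pointclass of $\infty$-Borel sets generates the same Boolean algebra as a canonical normed pointclass.
Thus, the description of differences of coanalytic sets by ordinal-time processes with mind-changes has a counterpart throughout the Wadge hierarchy.
\end{abstract}

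\maketitle

\section{Introduction}

\subsection{Summary}

A coanalytic set can be enumerated in ordinal stages, in such a way that the relation ``$x$ is enumerated before $y$'' is again coanalytic.
A pointclass with this feature is said to be \emph{normed}, or to have the \emph{prewellordering property}.
Kihara \cite{Kih} used the stages of coanalytic sets to read their differences as guessing processes with mind-changes.
This led him to a new proof of the Kechris--Martin theorem, which locates the pointclass of Wadge rank $\om_2$.
To carry such an analysis higher up the Wadge hierarchy, one first has to know which pointclasses have stages at all.

We work in $\mathsf{ZF}+\DC+\AD$.
Write $\neg\Gamma$ for the dual of a pointclass $\Gamma$, and $\Delta(\Gamma)$ for $\Gamma\cap\neg\Gamma$.
The weaker structural properties have long been understood in great generality.
Van Wesep \cite{VW} and Steel \cite{StSep} proved that, for any nonselfdual $\Gamma$, exactly one of $\Gamma$ and $\neg\Gamma$ has the separation property.
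Steel also proved that the other one has the reduction property under mild closure assumptions, for instance closure under countable unions and intersections.
Kechris then raised the following question, allowing that stronger closure assumptions might be needed.

\begin{question}[Kechris \cite{Ke77}]\label{que:Kechris}
Let $\Gamma$ be a nonselfdual pointclass closed under countable unions and intersections.
Is one of $\Gamma$ and $\neg\Gamma$ normed?
\end{question}

The work of Kechris \cite{Ke77}, Kechris--Solovay--Steel \cite{KSS} and Steel \cite{StCl} gives a positive answer when $\Gamma$ is also closed under $\exists^\R$ or $\forall^\R$; see \cite[Section 2]{Jac}.
This extra assumption is severe.
It excludes, for example, every pointclass strictly between two consecutive levels of the projective hierarchy.

In another direction, Louveau and Saint-Raymond \cite{LSR} used the explicit description of the Borel Wadge classes to show that a nonselfdual class of Borel sets has the reduction property if and only if it is normed.
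They left open whether this is a general phenomenon.
Recently, Ichikawa \cite{Ich} proved the equivalence for the classes $\bfP^1_n$ in $\mathsf{ZFC}$.
His argument again relies on a real quantifier.

Our main result removes the real quantifiers, and most of the remaining closure assumptions as well.
We assume that the sets involved are $\infty$-Borel (see Section \ref{sec:prelim}).
That every set of reals is $\infty$-Borel is one of the clauses of Woodin's axiom $\AD^+$.
It holds in every known model of $\AD$, and whether it follows from $\AD$ is a well-known problem.
If $L(\R)$ satisfies $\AD$, then it satisfies both $\DC$ and $\AD^+$ \cite{Ke84,Lar}, so in $L(\R)$ our results need no hypothesis beyond $\AD$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a nonselfdual pointclass of $\infty$-Borel sets which is closed under finite unions or under finite intersections.
Then exactly one of $\Gamma$ and $\neg\Gamma$ is normed, namely the one without the separation property.

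More generally, in place of the closure assumption it suffices that the intersection of any two $\Delta(\Gamma)$ sets belong to $\Gamma\cup\neg\Gamma$.
\end{theorem}

This answers Question \ref{que:Kechris} for $\infty$-Borel sets (see Section \ref{sec:Kechris}), and it extends the Louveau--Saint-Raymond equivalence to all the classes in the theorem.
The hypothesis on $\Delta(\Gamma)$ is modelled on Steel's reduction theorem \cite{StSep}.
Some hypothesis is needed, since there are dual pairs of Borel Wadge classes in which neither side has the reduction property; see \cite{LSR}.

We never try to put a norm on a given set.
Instead, we start with the sets that ought to count as decidable, and we construct a notion of enumerability for them.
Call a pointclass a \emph{local algebra} if it is closed under complements, finite unions, and definition by cases along a countable clopen partition.

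\begin{theorem}\label{thm:algebra}
Let $\Lambda$ be a local algebra which omits some $\infty$-Borel set.
Then there is a unique nonselfdual normed pointclass $\Sigma$ with $\Delta(\Sigma)=\Lambda$.
\end{theorem}

The class $\Sigma$ has a normal form (see Section \ref{sec:enumeration}).
There is a single function $r\colon\R\to\mathrm{Ord}$, the \emph{clock} of $\Sigma$, such that $\Sigma$ consists of the sets
\[
\{x:(\exists\alpha<r(f(x)))\;C(x,\alpha)\},
\]
where $f$ is continuous and $C$ is decidable in a sense determined by $\Lambda$.
The same construction produces $\bfS^0_1$ from the clopen sets, $\bfP^1_1$ from the Borel sets, $\bfS^1_2$ from $\bfD^1_2$, and $\bfP^1_3$ from $\bfD^1_3$.

Theorem \ref{thm:algebra} also applies to pointclasses with no closure properties at all.
Let $\BC(\Gamma)$ be the class of finite Boolean combinations of $\Gamma$ sets.

\begin{theorem}\label{thm:boolean}
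For every nonselfdual pointclass $\Gamma$ of $\infty$-Borel sets, there is a unique nonselfdual normed pointclass $\Sigma$ such that $\Delta(\Sigma)$ is a local algebra and
\[\Sigma\subseteq\Gamma\cup\neg\Gamma\subseteq\BC(\Sigma).\]
\end{theorem}

In the language of \cite{Kih}, membership in any $\Gamma$ set can be learned with a bounded finite number of mind-changes, by watching an ordinal-time enumeration which is no more complicated than $\Gamma$ or its dual.

\subsection{Preliminaries}\label{sec:prelim}

Our references for descriptive set theory and Wadge degrees are \cite{KeBook,Mos,AL}.
We write $\R$ for $\om^\om$, and identify $\R\times\R$ and $\om\times\R$ with $\R$.
We write $A\leW B$ if $A$ is a continuous preimage of $B$.
A \emph{pointclass} is a family of subsets of $\R$ which contains the clopen sets and is closed under continuous preimages.
It is \emph{closed under gluing} if it contains $\bigcup_n(A_n\cap K_n)$ whenever it contains each $A_n$ and $(K_n)_{n<\om}$ is a partition of $\R$ into (possibly empty) clopen sets.
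This is the last requirement in the definition of a local algebra.

A \emph{norm} on $A$ is a function $\varphi\colon A\to\mathrm{Ord}$.
We put $\varphi(x)=\infty$ for $x\notin A$.
The \emph{comparison relations} of $\varphi$ are
\[
x\leq^*y\iff x\in A\land\varphi(x)\leq\varphi(y),
\qquad
x<^*y\iff\varphi(x)<\varphi(y).
\]
If both are in $\Gamma$, then $\varphi$ is a \emph{$\Gamma$-norm}.
The class $\Gamma$ is \emph{normed} if every $\Gamma$ set has a $\Gamma$-norm.
We use the following standard consequences of $\AD$.

\begin{fact}\label{fact:basic}
\leavevmode
\begin{enumerate}
\item Every subset of a Polish space has the Baire property.
\item {\rm (Wadge's lemma)} For all $A$ and $B$, either $A\leW B$ or $\neg B\leW A$.
Hence, if $\Gamma$ is a pointclass and $A\notin\Gamma$, then every $\neg\Gamma$ set reduces to $A$.
\item If $\Gamma$ is nonselfdual, then $\Gamma$ has a universal set, and every set in $\Gamma\setminus\neg\Gamma$ is $\Gamma$-complete.
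In particular, $\Gamma$ and $\Delta(\Gamma)$ are closed under gluing.
\item If $\Gamma$ is nonselfdual and normed, then $\Gamma$ has the reduction property.
Consequently $\neg\Gamma$ has the separation property, $\Gamma$ does not, and $\neg\Gamma$ is not normed.
\end{enumerate}
\end{fact}

A \emph{circuit} of length $\theta\geq\om$ is a sequence $(B_\beta)_{\beta<\theta}$ of subsets of $\R$, together with a sequence of sets $S_\beta\subseteq\beta$, such that
\[B_\beta=\bigcup_{\alpha\in S_\beta}\neg B_\alpha\qquad(\om\leq\beta<\theta).\]
The sets $B_n$, $n<\om$, are its \emph{inputs}.
A set is \emph{$\infty$-Borel} if it occurs in a circuit whose inputs are the basic clopen sets.
This agrees with the usual definition by an infinitary Boolean code: list the subformulas of the code in order of rank, and express negations and wellordered disjunctions by the displayed operation.

\section{Clocks}\label{sec:clocks}

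\subsection{The hierarchy of norms}

Fix an infinite ordinal $\theta$.
A \emph{clock} is an arbitrary function $r\colon\R\to\theta$.
We think of $r(x)$ as the time available on input $x$.
Inequalities between clocks are pointwise; in particular, $r<s$ means that $r(x)<s(x)$ for every $x$.
Define
\[r\preceq s\iff r\leq s\circ f\text{ for some continuous }f\colon\R\to\R.\]
This preorder is known as the hierarchy of norms, or the Steel hierarchy \cite{vEMS,Dup,Low}.
It goes back to Moschovakis's proof of the first periodicity theorem.
We recall why it is a prewellorder.

A map $f\colon\R\to\R$ is \emph{Lipschitz} if $f(x)\upto n$ depends only on $x\upto n$ for all $n$.
It is a \emph{contraction} if $f(x)\upto(n+1)$ depends only on $x\upto n$ for all $n$.
In all our games, Players I and II alternately play the digits of reals $x$ and $y$, respectively.
So a strategy for II is a Lipschitz map, and a strategy for I is a contraction.

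\begin{lemma}\label{lem:hierarchy}
\leavevmode
\begin{enumerate}
\item For clocks $r$ and $s$, either $r\leq s\circ f$ for a Lipschitz map $f$, or $s<r\circ g$ for a contraction $g$.
\item There are no sequences of clocks $r_n$ and contractions $g_n$ with $r_{n+1}<r_n\circ g_n$ for all $n<\om$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), consider the game which II wins if and only if $r(x)\leq s(y)$.
For (2), there are reals $x_n$ with $x_n=g_n(x_{n+1})$ for all $n$: define the strings $x_n\upto k$ simultaneously by recursion on $k$.
Then $(r_n(x_n))_{n<\om}$ is a strictly decreasing sequence of ordinals.
\end{proof}

By $\DC$, it follows that $\preceq$ is a prewellorder.
Let $|r|$ be the \emph{rank} of $r$ in it.
Note that $|r\circ f|\leq|r|$ for continuous $f$.

Call a clock $r$ \emph{patient} if $r\leq r\circ g$ for some contraction $g$.
This plays the role of nonselfduality; see Block \cite{Blo} for the Steel--Van Wesep theorem in this setting.
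We need only the following way of finding patient clocks.
Put $r_{[k]}(x)=r(k\fr x)$.

\begin{lemma}\label{lem:patient}
Let $\mathcal C$ be a nonempty set of clocks such that, for every $r\in\mathcal C$, there is $k<\om$ with $r_{[k]}\in\mathcal C$.
Then $\mathcal C$ contains a patient clock.
\end{lemma}

\begin{proof}
If $r\leq r_{[k]}\circ f$ for a Lipschitz map $f$, then the contraction $x\mapsto k\fr f(x)$ shows that $r$ is patient.
Suppose that $\mathcal C$ has no patient member.
By Lemma \ref{lem:hierarchy} (1), for each $r\in\mathcal C$ there are then $r_{[k]}\in\mathcal C$ and a contraction $g$ with $r_{[k]}<r\circ g$.
By $\DC$, this contradicts Lemma \ref{lem:hierarchy} (2).
\end{proof}

\subsection{Racing two clocks}

Suppose that a set and its complement are both enumerated within the time given by $r$.
Run the two enumerations side by side, and stop when one of them succeeds or one of them runs out of time.
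The stopping time exceeds neither time limit, and it is always strictly below one of them.
The next lemma shows that this small gain already lowers the rank.
Its proof is a variant of the Martin--Monk category argument.

\begin{lemma}\label{lem:race}
Let $r$ be a patient clock, let $s$ be a clock, and let $f_0,f_1$ be continuous.
Suppose that, for every $x$,
\[s(x)\leq r(f_0(x))\quad\text{and}\quad s(x)\leq r(f_1(x)),\]
and at least one of these two inequalities is strict.
Then $|s|<|r|$.
\end{lemma}

\begin{proof}
Otherwise, $r\leq s\circ e$ for some continuous $e$.
Put $h_0=f_0\circ e$ and $h_1=f_1\circ e$, and let $h_2$ be a contraction with $r\leq r\circ h_2$.
Then, for every $x$,
\begin{equation}\label{eq:race}
r(x)\leq r(h_i(x))\text{ for all }i<3,\qquad r(x)<r(h_i(x))\text{ for some }i<2.
\end{equation}

For $u\in 3^{m}$, put $h_u=h_{u(0)}\circ\dots\circ h_{u(m-1)}$.
The range of $h_u$ can only shrink as $u$ is extended.
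Let $O_k$ be the set of all $\ep\in 3^\om$ such that, for some $m$, all points in the range of $h_{\ep\upto m}$ have the same first $k$ digits.
This set is open.
To see that it is dense, let $a$ be the fixed point of $h_2$.
Every point in the range of the $j$-th iterate of $h_2$ extends $a\upto j$.
Given $u$, the map $h_u$ is continuous at $a$, so for large $j$ all extensions of $u\fr 2^j$ belong to $O_k$.
Here $2^j$ denotes the string of $j$ twos.

Let $G$ be the set of all $\ep$ such that every tail $\ep^{(n)}=(\ep(n),\ep(n+1),\dots)$ belongs to $\bigcap_kO_k$.
Then $G$ is comeager and closed under taking tails.
For $\ep\in G$, the limit $x_\ep=\lim_mh_{\ep\upto m}(a)$ exists.
By continuity of $h_i$,
\[x_{i\fr\delta}=h_i(x_\delta)\qquad\text{whenever }i\fr\delta\in G.\]
Hence, by \eqref{eq:race}, the sequence of ordinals $(r(x_{\ep^{(n)}}))_{n<\om}$ is nonincreasing for each $\ep\in G$.
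Let $G_n$ be the set of all $\ep\in G$ for which this sequence is constant from $n$ on.
Then $G=\bigcup_nG_n$, so some $G_n$ is nonmeager.
By the Baire property, $G_n$ is comeager in the set of extensions of some string $u$, and we may assume that $u$ has length at least $n$.
Choose $\delta$ such that both $u\fr0\fr\delta$ and $u\fr1\fr\delta$ belong to $G_n$.
Then
\[r(h_0(x_\delta))=r(x_\delta)=r(h_1(x_\delta)),\]
which contradicts \eqref{eq:race}.
\end{proof}

\section{Enumeration along a clock}\label{sec:enumeration}

In this section we prove Theorem \ref{thm:algebra}.
Fix a local algebra $\Lambda$ and a circuit $(B_\beta)_{\beta<\theta}$ whose inputs belong to $\Lambda$, but which contains a set outside $\Lambda$.
All clocks take values in this $\theta$.

\subsection{Readable clocks}

The idea of obtaining a norm from the first wellordered union that leaves $\Lambda$ comes from Kechris--Solovay--Steel \cite{KSS}.
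There, unions are measured by their length.
That measure is too coarse for us, since the unions of $\om_1$ many Borel sets already include all $\bfS^1_2$ sets.
We let the length depend on the input, and measure it by its rank in the hierarchy of norms.
Steel's bounded unions \cite{StCl} and Kihara's $\om_1$-prewellordered coproducts \cite{Kih} are earlier operations of this kind.

We must also say which tests $C(x,\alpha)$ an enumeration may perform.
It is not enough to require that each set $\{x:C(x,\alpha)\}$ be in $\Lambda$, because we shall have to evaluate the test at a time which depends on $x$.
We therefore require that the result be in $\Lambda$ whenever that time is given by a smaller clock.
The clocks, in turn, must be accessible to such tests.

\begin{definition}\label{def:readable}
We define two notions by simultaneous recursion on the ordinal $\nu$.
\begin{enumerate}
\item A relation $C\subseteq\R\times\theta$ is \emph{$\nu$-decidable} if
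\[\{x:C(f(x),q(x))\}\in\Lambda\]
for every continuous $f$ and every readable clock $q$ with $|q|<\nu$.
\item A clock $r$ of rank $\nu$ is \emph{readable} if the relations $\alpha<r(x)$ and $\alpha=r(x)$ are $\nu$-decidable.
\end{enumerate}
For a readable clock $r$, let $\Sigma(r)$ be the class of all sets
\[\{x:(\exists\alpha<r(f(x)))\;C(x,\alpha)\},\]
where $f$ is continuous and $C$ is $|r|$-decidable.
\end{definition}

The following is immediate from the definition and the inequality $|r\circ f|\leq|r|$.
We use it without further comment.

\begin{obs}
\leavevmode
\begin{enumerate}
\item A $\nu$-decidable relation is $\mu$-decidable for all $\mu\leq\nu$.
\item The $\nu$-decidable relations are closed under finite Boolean operations, and under continuous substitution in the real variable.
\item If $r$ is readable and $f$ is continuous, then $r\circ f$ is readable.
\item $\Sigma(r)$ is closed under continuous preimages.
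\end{enumerate}
\end{obs}

\subsection{Leaving the algebra}

We first show that $\Sigma(r)\not\subseteq\Lambda$ for some readable $r$.
If this failed, we would like to evaluate the circuit inside $\Lambda$.
The difficulty is that its wiring $(S_\beta)$ is an arbitrary relation on ordinals, whereas readability concerns only $<$ and $=$.
Determinacy closes this gap.

\begin{lemma}\label{lem:measurable}
Assume that $\Sigma(r)\subseteq\Lambda$ for every readable clock $r$.
Then, for all readable clocks $r_1,\dots,r_n$ and every $X\subseteq\theta^n$,
\[A=\{x:(r_1(x),\dots,r_n(x))\in X\}\in\Lambda.\]
\end{lemma}

\begin{proof}
Fix $n\geq1$.
We argue by induction on $(|r_1|,\dots,|r_n|)$ in the lexicographic order, for all $X$ simultaneously.
Put $t(x)=(r_1(x),\dots,r_n(x))$.
Consider the game which II wins if and only if
\[t(x)<_{\rm lex}t(y)\qquad\text{or}\qquad t(x)=t(y)\notin X.\]
If $h$ is a winning strategy for II, then $t(x)<_{\rm lex}t(h(x))$ for all $x\in A$.
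If $h$ is a winning strategy for I, then $t(y)<_{\rm lex}t(h(y))$ for all $y\notin A$.
Since $\Lambda$ is closed under complements, we may replace $X$ by its complement.
So we may assume that there is a continuous $h$ such that
\[x\in A\implies r_i(x)<r_i(h(x))\text{ for some }i.\]

Define
\[C_i(x,\alpha)\iff\alpha=r_i(x)\;\land\;(r_1(x),\dots,\alpha,\dots,r_n(x))\in X,\]
where $\alpha$ stands in the $i$-th place.
Then
\[A=\bigcup_{i=1}^n\{x:(\exists\alpha<r_i(h(x)))\;C_i(x,\alpha)\}.\]
The first conjunct of $C_i$ is $|r_i|$-decidable because $r_i$ is readable.
So is the second: if $f$ is continuous and $q$ is readable with $|q|<|r_i|$, then the induction hypothesis applies to the tuple $(r_1\circ f,\dots,q,\dots,r_n\circ f)$.
Thus, the $i$-th set in the union belongs to $\Sigma(r_i)\subseteq\Lambda$, and so $A\in\Lambda$.
\end{proof}

\begin{prop}\label{prop:leave}
There is a readable clock $r$ with $\Sigma(r)\not\subseteq\Lambda$.
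\end{prop}

\begin{proof}
Suppose not.
By Lemma \ref{lem:measurable}, if $r$ is readable and $X\subseteq\theta^2$, then the relation $(\alpha,r(x))\in X$ is $\nu$-decidable for every $\nu$.

We first deal with the inputs of the circuit.
We claim that, for every readable $r$ and every sequence $(K_n)_{n<\om}$ of sets in $\Lambda$,
\begin{equation}\label{eq:inputs}
\{x:r(x)<\om\land x\in K_{r(x)}\}\in\Lambda.
\end{equation}
We use induction on $|r|$, for all sequences simultaneously.
The set in \eqref{eq:inputs} is the union of $\{x\in K_0:r(x)=0\}$, which is in $\Lambda$ by Lemma \ref{lem:measurable}, and
\[\{x:(\exists\alpha<r(x))\;[\,r(x)=\alpha+1\;\land\;(\alpha<\om\land x\in K_{\alpha+1})\,]\}.\]
The relation $r(x)=\alpha+1$ is $|r|$-decidable by the first paragraph.
The relation in parentheses is $|r|$-decidable by the induction hypothesis, applied to the sequences $(f^{-1}[K_{n+1}])_{n<\om}$ for continuous $f$.
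So the displayed set is in $\Sigma(r)\subseteq\Lambda$.
This proves \eqref{eq:inputs}.

Next, we claim that, for every readable $r$ and every continuous $f$,
\begin{equation}\label{eq:gates}
\{x:f(x)\in B_{r(x)}\}\in\Lambda.
\end{equation}
Again we use induction on $|r|$.
The part of this set on which $r(x)<\om$ is in $\Lambda$ by \eqref{eq:inputs}.
The remaining part is
\[\{x:(\exists\alpha<r(x))\;[\,(r(x)\geq\om\land\alpha\in S_{r(x)})\;\land\;f(x)\notin B_\alpha\,]\}.\]
The relation in parentheses is $|r|$-decidable by the first paragraph, and $f(x)\notin B_\alpha$ is $|r|$-decidable by the induction hypothesis.
So this part is in $\Sigma(r)\subseteq\Lambda$, which proves \eqref{eq:gates}.

Finally, every constant clock is readable by Lemma \ref{lem:measurable}.
Applying \eqref{eq:gates} to constant clocks, we get $B_\beta\in\Lambda$ for all $\beta<\theta$.
This contradicts the choice of the circuit.
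\end{proof}

\subsection{The first clock to leave}

Let $\nu$ be the least rank of a readable clock $q$ with $\Sigma(q)\not\subseteq\Lambda$.
For the rest of this section, \emph{decidable} means $\nu$-decidable.

\begin{lemma}\label{lem:critical}
There is a patient readable clock $r$ of rank $\nu$ with $\Sigma(r)\not\subseteq\Lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of readable clocks $r$ with $|r|\leq\nu$ such that
\[A=\{x:(\exists\alpha<r(x))\;C(x,\alpha)\}\notin\Lambda\]
for some decidable $C$.
The set $\mathcal C$ is nonempty, as it contains a clock of the form $q\circ f$ with $q$ as in the definition of $\nu$.
Each $r\in\mathcal C$ satisfies $\Sigma(r)\not\subseteq\Lambda$, and therefore has rank exactly $\nu$.

Let $r$, $C$ and $A$ be as displayed.
Since $\Lambda$ is closed under gluing, there is $k$ such that the set
\[\{x:k\fr x\in A\}=\{x:(\exists\alpha<r_{[k]}(x))\;C(k\fr x,\alpha)\}\]
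is not in $\Lambda$.
So $r_{[k]}\in\mathcal C$.
Now apply Lemma \ref{lem:patient}.
\end{proof}

Fix such an $r$, and put $\Sigma=\Sigma(r)$.
The minimality of $\nu$ allows a test to inspect the whole past of an enumeration.

\begin{lemma}\label{lem:bounded}
If $C$ is decidable, then so are the relations $(\exists\beta<\alpha)\,C(x,\beta)$ and $(\exists\beta\leq\alpha)\,C(x,\beta)$.
\end{lemma}

\begin{proof}
If $f$ is continuous and $q$ is readable with $|q|<\nu$, then
\[\{x:(\exists\beta<q(x))\;C(f(x),\beta)\}\in\Sigma(q)\subseteq\Lambda.\]
So the first relation is decidable.
The second is its union with $C$.
\end{proof}

Since $r$ is readable, we can include the time limit in the test.
That is, for every $A\in\Sigma$ there are a decidable $C$ and a continuous $f$ such that
\[A=\{x:(\exists\alpha)\;C(x,\alpha)\},\qquad C(x,\alpha)\implies\alpha<r(f(x)).\]
We call such a pair $(C,f)$ an \emph{enumeration} of $A$.

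\begin{prop}\label{prop:normed}
Every set in $\Sigma$ has a $\Sigma$-norm.
\end{prop}

\begin{proof}
Let $(C,f)$ be an enumeration of $A$.
For $x\in A$, let $\varphi(x)$ be the least $\alpha$ with $C(x,\alpha)$.
Then
\begin{align*}
x\leq^*y&\iff(\exists\alpha<r(f(x)))\;[\,C(x,\alpha)\land\neg(\exists\beta<\alpha)\,C(y,\beta)\,],\\
x<^*y&\iff(\exists\alpha<r(f(x)))\;[\,C(x,\alpha)\land\neg(\exists\beta\leq\alpha)\,C(y,\beta)\,].
\end{align*}
By Lemma \ref{lem:bounded}, the expressions in brackets are decidable relations of the real $(x,y)$ and the ordinal $\alpha$.
\end{proof}

It remains to show that we have not gone too far beyond $\Lambda$.
This is an analogue of Post's theorem that a set is computable if it and its complement are both enumerable.

\begin{prop}\label{prop:post}
If $A\in\Sigma$ and $\neg A\in\Sigma$, then $A\in\Lambda$.
\end{prop}

\begin{proof}
Let $(C_0,f_0)$ and $(C_1,f_1)$ be enumerations of $A$ and $\neg A$, respectively.
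Consider the decidable relation
\[E(x,\alpha)\iff C_0(x,\alpha)\lor C_1(x,\alpha)\lor\alpha=r(f_0(x))\lor\alpha=r(f_1(x)),\]
and let $s(x)$ be the least $\alpha$ with $E(x,\alpha)$.
Then $s\leq r\circ f_0$ and $s\leq r\circ f_1$.
Moreover,
\[x\in A\implies s(x)<r(f_0(x)),\qquad x\notin A\implies s(x)<r(f_1(x)).\]
As $r$ is patient, Lemma \ref{lem:race} gives $|s|<\nu$.
The clock $s$ is readable by Lemma \ref{lem:bounded}, since
\begin{align*}
\alpha<s(x)&\iff\neg(\exists\beta\leq\alpha)\,E(x,\beta),\\
\alpha=s(x)&\iff E(x,\alpha)\land\neg(\exists\beta<\alpha)\,E(x,\beta).
\end{align*}

Now let $D(x,\alpha)$ be the decidable relation $C_0(x,\alpha)\lor\alpha=r(f_1(x))$.
It says that $x$ is enumerated into $A$, or that the time for enumerating $x$ into $\neg A$ has just run out.
If $x\in A$, then the second and third disjuncts of $E(x,s(x))$ fail, so $D(x,s(x))$ holds.
If $x\notin A$, then both disjuncts of $D(x,s(x))$ fail.
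Hence
\[A=\{x:D(x,s(x))\}.\]
Since $D$ is $\nu$-decidable and $s$ is a readable clock of rank less than $\nu$, this set is in $\Lambda$ by Definition \ref{def:readable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
As $\Lambda$ omits an $\infty$-Borel set, there is a circuit of the kind fixed at the start of this section.
Let $\Sigma$ be as above.
It contains a set outside $\Lambda=\neg\Lambda$, so $\Lambda\subseteq\Sigma$ by Wadge's lemma.
Together with Proposition \ref{prop:post}, this gives $\Delta(\Sigma)=\Lambda\neq\Sigma$.
Thus $\Sigma$ is a nonselfdual pointclass, and it is normed by Proposition \ref{prop:normed}.

By Wadge's lemma, two nonselfdual pointclasses are equal, or dual, or one is contained in the ambiguous class of the other.
So $\Sigma$ and $\neg\Sigma$ are the only nonselfdual pointclasses with ambiguous class $\Lambda$.
Uniqueness now follows from Fact \ref{fact:basic} (4).
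\end{proof}

\section{Solution to Kechris's problem}\label{sec:Kechris}

If a nonselfdual $\Gamma$ is closed under both finite unions and finite intersections, then $\Delta(\Gamma)$ is a local algebra.
So Theorem \ref{thm:algebra} already answers Question \ref{que:Kechris} for $\infty$-Borel sets.
To weaken the closure assumptions, we apply it to the largest local algebra inside $\Delta(\Gamma)$, and then climb up to $\Gamma$ by finite Boolean operations.

\subsection{The largest algebra below a pointclass}

For a set $A$, let $\BC(A)$ be the Boolean algebra generated by the clopen sets and the continuous preimages of $A$.
It is a pointclass, so $B\in\BC(A)$ implies $\BC(B)\subseteq\BC(A)$.

\begin{lemma}\label{lem:largest}
If $\Gamma$ is nonselfdual, then $\Lambda_\Gamma=\{A:\BC(A)\subseteq\Delta(\Gamma)\}$ is a local algebra.
\end{lemma}

\begin{proof}
Clearly, $\Lambda_\Gamma$ is a pointclass closed under complements.
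Given $A,B\in\Lambda_\Gamma$, by Wadge's lemma we may assume that $B\in\BC(A)$.
Then $A\cup B\in\BC(A)$, so $A\cup B\in\Lambda_\Gamma$.

Let $A=\bigcup_n(A_n\cap K_n)$, where $A_n\in\Lambda_\Gamma$ and $(K_n)$ is a clopen partition.
Any $B\in\BC(A)$ is a Boolean combination of clopen sets and finitely many continuous preimages $f_i^{-1}[A]$, $i<m$.
The sets $\bigcap_{i<m}f_i^{-1}[K_{n_i}]$ form a countable clopen partition.
On each of them, $B$ agrees with a set in $\Lambda_\Gamma\subseteq\Delta(\Gamma)$.
By gluing, $B\in\Delta(\Gamma)$.
Thus $A\in\Lambda_\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boolean}]
The local algebra $\Lambda_\Gamma$ omits the $\Gamma$-complete sets, which are $\infty$-Borel.
Let $\Sigma$ be given by Theorem \ref{thm:algebra}, so that $\Delta(\Sigma)=\Lambda_\Gamma$.

If $\Sigma$ contained a set outside $\Gamma\cup\neg\Gamma$, then it would include both $\Gamma$ and $\neg\Gamma$ by Wadge's lemma.
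This would give $\Gamma\subseteq\Delta(\Sigma)\subseteq\Delta(\Gamma)$, which is impossible.
Hence $\Sigma\subseteq\Gamma\cup\neg\Gamma$.
On the other hand, $\Sigma\not\subseteq\Lambda_\Gamma$, so $\BC(\Sigma)\not\subseteq\Delta(\Gamma)$.
Since $\BC(\Sigma)$ is a pointclass closed under complements, it includes $\Gamma\cup\neg\Gamma$ by Wadge's lemma.

Suppose that $\Sigma'$ is another class as in the theorem.
Then $\BC(\Sigma')=\BC(\Gamma)=\BC(\Sigma)$.
As $\Delta(\Sigma)$ and $\Delta(\Sigma')$ are Boolean algebras, neither of $\Sigma$ and $\Sigma'$ can be contained in the ambiguous class of the other.
They are not dual, since both are normed.
So they are equal.
\end{proof}

\subsection{Unions of differences}

The next lemma uses an argument of Steel \cite{StCl}, which transfers closure properties from $\Delta(\Sigma)$ to $\Sigma$ by means of separation.

\begin{lemma}\label{lem:intersection}
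If $\Sigma$ is nonselfdual and normed, and $\Delta(\Sigma)$ is a local algebra, then $\Sigma$ is closed under finite intersections.
\end{lemma}

\begin{proof}
Otherwise, by Wadge's lemma, every $\neg\Sigma$ set is an intersection of two $\Sigma$ sets.
So any two disjoint $\Sigma$ sets can be written as $P_0\cup P_1$ and $Q_0\cup Q_1$ with $P_i,Q_j\in\neg\Sigma$.
By separation for $\neg\Sigma$, there are $D_{ij}\in\Delta(\Sigma)$ with $P_i\subseteq D_{ij}\subseteq\neg Q_j$.
Then $\bigcup_i\bigcap_jD_{ij}\in\Delta(\Sigma)$ separates $P_0\cup P_1$ from $Q_0\cup Q_1$.
Thus $\Sigma$ has the separation property, contrary to Fact \ref{fact:basic} (4).
\end{proof}

Consider a set of the form $\bigcup_i(A_i\setminus B_i)$.
A learner gains a reason to accept $x$ when $x$ enters $A_i$, and loses that reason if $x$ enters $B_i$.
We rank $x$ by the time of its earliest reason which is never lost.

\begin{lemma}\label{lem:differences}
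Let $\Sigma$ be nonselfdual and normed.
Let $I$ be countable, and let $A_i,B_i\in\Sigma$ for $i\in I$.
Then $A=\bigcup_{i\in I}(A_i\setminus B_i)$ has a norm each of whose comparison relations has the form
\[\bigcup_{i\in I}\big(E_i\setminus(B_i\times\R)\big),\qquad E_i=\bigcap_{j\in I}\big(F_{ij}\cup(A_i\times B_j)\big),\]
where $F_{ij}\subseteq A_i\times\R$ belongs to $\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $I\subseteq\om$.
The set $\{i\fr x:i\in I\land x\in A_i\}$ is in $\Sigma$ by gluing.
Let $\varphi$ be a $\Sigma$-norm on it, and put
\[\psi(x)=\min\{\varphi(i\fr x):i\in I\land x\notin B_i\},\]
with $\min\emptyset=\infty$.
Then $\psi$ is a norm on $A$.
We have $\psi(x)<\psi(y)$ if and only if there is $i$ with $x\in A_i\setminus B_i$ such that, for every $j$, either $y\in B_j$ or $\varphi(i\fr x)<\varphi(j\fr y)$.
So for the strict relation we take $F_{ij}=\{(x,y):i\fr x<^*j\fr y\}$, where $<^*$ refers to $\varphi$.
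For the other relation, replace $<^*$ by $\leq^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Gamma$ is closed under finite unions or under finite intersections, then one of $\Gamma$ and $\neg\Gamma$ is closed under finite intersections.
So it suffices to prove the general statement.
By taking complements, its hypothesis implies that the union and the difference of any two $\Delta(\Gamma)$ sets also belong to $\Gamma\cup\neg\Gamma$.

Let $\Sigma$ be given by Theorem \ref{thm:boolean}.
It is closed under finite intersections by Lemma \ref{lem:intersection}.
For $n\geq1$, define a pointclass $M_n$ as follows.
\begin{itemize}
\item If $\Sigma$ is closed under finite unions, then $M_n$ consists of the sets $\bigcup_{i<n}(A_i\setminus B_i)$ with $A_i,B_i\in\Sigma$.
\item Otherwise, $M_n$ consists of the sets $\bigcup_{i<n}A_i$ with $A_i\in\Sigma$.
\end{itemize}
Each $M_n$ is closed under gluing, since $\Sigma$ is.
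It is normed by Lemma \ref{lem:differences}: the sets $E_i$ are in $\Sigma$ in both cases, where in the second case we take $B_i=\emptyset$.

Moreover, $\bigcup_nM_n=\BC(\Sigma)$.
In the first case, this follows from the disjunctive normal form.
In the second case, $M_2\not\subseteq\Sigma$, so $\neg\Sigma\subseteq M_2$ by Wadge's lemma.
Then $\bigcup_nM_n$ includes $\Sigma\cup\neg\Sigma$, and it is closed under finite unions and intersections.

Hence, there is a first class $N$ in the sequence
\[\Sigma,\ M_1,\ M_2,\ M_4,\ M_8,\ \dots\]
which is not contained in $\Delta(\Gamma)$.
We claim that $N\subseteq\Gamma\cup\neg\Gamma$.
For the first term, this is part of Theorem \ref{thm:boolean}.
For a later term, every set in $N$ is a union or a difference of two sets from the preceding term, and these lie in $\Delta(\Gamma)$.
This proves the claim.

Thus $N$ contains a set in $\Gamma\setminus\neg\Gamma$ or a set in $\neg\Gamma\setminus\Gamma$.
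It cannot contain sets $U$ and $V$ of both kinds, since it would then contain their join
\[\{0\fr x:x\in U\}\cup\{1\fr x:x\in V\},\]
which is in neither $\Gamma$ nor $\neg\Gamma$.
Therefore $N=\Gamma$ or $N=\neg\Gamma$.
As $N$ is normed, the theorem follows from Fact \ref{fact:basic} (4).
\end{proof}

\section{Beyond the prewellordering theorem}

\subsection{Difference hierarchies}

We now return to the two hierarchies studied in \cite{Kih}.
For $1\leq\eta<\om_1$, the class $D_\eta(\Gamma)$ consists of the sets $\bigcup_{\xi\in I}(P_\xi\setminus\bigcup_{\zeta<\xi}P_\zeta)$, where $(P_\xi)_{\xi<\eta}$ is an increasing sequence of $\Gamma$ sets and $I$ is the set of $\xi<\eta$ of parity opposite to that of $\eta$.
The class $D^*_\eta(\Gamma)$ consists of the sets $\bigcup_{\xi\in I}(P_\xi\setminus P_{\xi+1})$, where $(P_\xi)_{\xi<\eta}$ is a decreasing sequence of $\Gamma$ sets, $P_\eta=\emptyset$, and $I$ is the set of even $\xi<\eta$.

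\begin{cor}
Let $\Gamma$ be a nonselfdual pointclass of $\infty$-Borel sets which is closed under countable unions and intersections and lacks the separation property.
Then $D_\eta(\Gamma)$ and $D^*_\eta(\Gamma)$ are normed for all $1\leq\eta<\om_1$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, $\Gamma$ is normed.
Apply Lemma \ref{lem:differences} with $A_\xi=P_\xi$ for $\xi\in I$, and with $B_\xi\subseteq P_\xi$ the set subtracted from it above.
The resulting sets $E_\xi\subseteq P_\xi\times\R$ are in $\Gamma$.
Put $P'_\xi=E_\xi\cup(B_\xi\times\R)$ for $\xi\in I$, and $P'_\xi=P_\xi\times\R$ otherwise.
This sequence is monotone in the same direction as $(P_\xi)$.
For $\xi\in I$, the set subtracted from $P'_\xi$ is $B_\xi\times\R$.
So its difference is the comparison relation in question.
\end{proof}

\subsection{Inductive definitions}

Once stages are available, Moschovakis's proof of the norm induction theorem \cite[Section 7C]{Mos} applies.
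It yields closure properties whose statements do not mention norms.
Say that an operator $\Phi\colon\mathcal P(\R)\to\mathcal P(\R)$ is \emph{$\Gamma$ on $\Gamma$} if $\{(z,x):x\in\Phi(Q_z)\}\in\Gamma$ for every $Q\subseteq\R\times\R$ in $\Gamma$.
Here $Q_z$ is the section of $Q$ at $z$.

\begin{cor}\label{cor:induction}
Let $\Gamma$ be as in Theorem \ref{thm:main}, and suppose that it lacks the separation property.
Then the least fixed point of any monotone $\Gamma$ on $\Gamma$ operator belongs to $\Gamma$.
\end{cor}

\begin{proof}
Let $V\in\Gamma$ be universal for the $\Gamma$ subsets of $\R\times\R$, and define $G(\langle a,b\rangle,x)\iff V(a,b,x)$.
For every $P\subseteq\R\times\R$ in $\Gamma$ there is $e$ with $G_e=P_e$.
Indeed, choose $a$ such that $V(a,b,x)\iff P(\langle b,b\rangle,x)$ for all $b,x$, and put $e=\langle a,a\rangle$.

Let $\Phi$ be a monotone $\Gamma$ on $\Gamma$ operator with least fixed point $J$.
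By Theorem \ref{thm:main}, there is a $\Gamma$-norm on $G$.
So we can find $e$ such that
\[x\in G_e\iff x\in\Phi(\{y:(e,y)<^*(e,x)\}).\]
Induction on the norm of $(e,x)$ shows that $G_e\subseteq J$.
If $x\notin G_e$, then $\{y:(e,y)<^*(e,x)\}=G_e$, so $x\notin\Phi(G_e)$.
Thus $\Phi(G_e)\subseteq G_e$, and hence $J=G_e\in\Gamma$.
\end{proof}

\begin{cor}
Let $\Gamma$ be a nonselfdual pointclass of $\infty$-Borel sets which is closed under countable unions and intersections.
Then whichever of $\Gamma$ and $\neg\Gamma$ has the separation property is closed under the Suslin operation.
\end{cor}

\begin{proof}
Say that $\neg\Gamma$ has the separation property, and let $(B_u)_{u\in\om^{<\om}}$ be a family of $\neg\Gamma$ sets.
The operator
\[\Phi(Z)=\{(u,x):x\notin B_u\lor(\forall n)\;(u\fr n,x)\in Z\}\]
on subsets of $\om^{<\om}\times\R$ is monotone and $\Gamma$ on $\Gamma$.
A real $x$ lies outside $\bigcup_{y\in\R}\bigcap_nB_{y\upto n}$ if and only if $(\emptyset,x)$ belongs to the least fixed point of $\Phi$.
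Apply Corollary \ref{cor:induction}.
\end{proof}

\subsection{Questions}

The $\infty$-Borel hypothesis was used only in Proposition \ref{prop:leave}, where the inputs of the circuit may be any sets in $\Lambda$.
In particular, if $\Lambda$ is not closed under countable unions, then the conclusion of Theorem \ref{thm:algebra} follows from $\AD+\DC$ alone.

To remove the hypothesis altogether, one would have to prove a weak form of it.
Indeed, if $\varphi$ is a $\Sigma$-norm on $A$ and $y\in A$, then
\[\{x:x\leq^*y\}=\{x:\neg\,y<^*x\}\in\Delta(\Sigma).\]
So the ambiguous class of a nonselfdual normed pointclass is never closed under wellordered unions.
Hence, if the conclusion of Theorem \ref{thm:algebra} holds for all local algebras other than $\mathcal P(\R)$, then $\mathcal P(\R)$ is the closure of the clopen sets under complements and wellordered unions.

\begin{question}
Does $\AD+\DC$ prove Theorem \ref{thm:main} without the $\infty$-Borel hypothesis?
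\end{question}

We have also not settled the problem of Louveau and Saint-Raymond for pointclasses with no closure properties.
By Theorem \ref{thm:boolean}, what remains in the $\infty$-Borel case is to analyze the classes between a normed class $\Sigma$ and $\BC(\Sigma)$.

\begin{question}
Under $\AD^+$, is every nonselfdual pointclass with the reduction property normed?
\end{question}

\end{document}
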